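\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{thmintro}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\SO}{\mathrm{SO}}
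\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\gd}[2]{\nabla #1\!\cdot\!\nabla #2}

\title{Green potentials, the Igusa cusp form, and Ricci-flat K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Ricci-flat metric on a K3 surface, we compute a curvature-type tensor, built from harmonic forms and the square of the Green operator, as a genus two theta lift of the reciprocal of the Igusa cusp form. This proves the two-loop prediction of the duality between M-theory on K3 and the heterotic string on a $3$-torus.
\end{abstract}

\maketitle

\section{Introduction}

A Ricci-flat metric of volume one on the K3 manifold $X$ is determined by its period point, the $3$-plane $P\subset H^2(X,\R)$ of self-dual classes. No closed formula for the metric is known, and there is no evident way to read off from $P$ a quantity that involves the Green operator. String theory predicts that this is nevertheless possible for two such quantities.

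To describe them, identify classes $a,b\in P^\perp$ with anti-self-dual harmonic forms. Let $f_{ab}$ be their pointwise inner product, and let the \emph{Green potential} $\varphi_{ab}$ be the function of mean zero with $\Delta\varphi_{ab}=f_{ab}-\int_Xf_{ab}$. Put
\[
Q(a)=\int_X|\nabla\varphi_{aa}|^2,\qquad
R(a,b)=\int_X\big(\varphi_{aa}\varphi_{bb}-\varphi_{ab}^2\big).
\]
Thus $Q$ contains the Green operator once and $R$ contains it twice. In eleven-dimensional supergravity on $X$, they are the four- and six-derivative couplings of the gauge fields produced by the exchange of massive modes. By the conjectural duality with the heterotic string on a $3$-torus \cite{Witten}, they should be given by a one-loop and a two-loop string amplitude, that is, by integrals over the moduli of curves of genus one and two.

The one-loop amplitude was studied from this point of view by Kiritsis, Obers and Pioline \cite{KOP}. The two-loop formula was proposed by Lin, Shao, Wang and Yin \cite[(1.3), (1.5)]{LSWY} for string theory and the sigma model on K3, and was analysed further by Bossard, Cosnier-Horeau and Pioline \cite{BCP}. Its large volume limit is a statement about $R$, hence a statement of Riemannian geometry. The arguments for it rest on supersymmetry and duality, and as far as we know it has not been derived from the metric.

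We prove this statement and determine the constant.

\begin{thmintro}\label{A}
For every Ricci-flat metric of volume one on $X$ and all anti-self-dual harmonic forms $a,b$,
\[
\int_X\big(\varphi_{aa}\varphi_{bb}-\varphi_{ab}^2\big)
=\frac1{128\pi^3}\int^{\mathrm{reg}}_{\Sp_4(\Z)\backslash\mathfrak H_2}
\frac{\theta[\det(z_a,z_b)^2](\Omega)}{\Phi_{10}(\Omega)}\,d\mu_2 .
\]
Here $\Phi_{10}$ is the Igusa cusp form, and $\theta[\det(z_a,z_b)^2]$ is the genus two Siegel theta series of $H^2(X,\Z)$ at the period point, with a polynomial insertion.
\end{thmintro}

The theta series and the regularization are defined in Sections \ref{s:kernel} and \ref{s:two}. The theorem concerns the classical limit only, and we prove nothing about the sigma model. One consequence is that a Massey product formed with the operator $dd_Id_Jd_K$ can be non-zero on a K3 surface (Corollary \ref{c:massey}).

The proof compares differential equations in the period point. Let $W\subset H^2(X,\R)$ be a subspace of signature $(3,1)$. The positive $3$-planes $P\subset W$ form a hyperbolic $3$-space $\HH_W$, whose Laplacian we denote by $\cL$. Let $\alpha$ be a unit normal of $P$ in $W$, and fix a unit vector $b\perp W$. Let $A$ be the symmetric $4$-linear form on $P^\perp$ with $A(a,a,a,a)=3Q(a)$. With $k$ running over an orthonormal basis of $P^\perp$, set
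\[
\cS(A)=\sum_k\big(A(\alpha,\alpha,\alpha,k)A(\alpha,b,b,k)-A(\alpha,\alpha,b,k)^2\big).
\]

\begin{thmintro}\label{B}
At all points of $\HH_W$ that are periods of smooth metrics,
\[
\cL\,Q(\alpha)=15\,Q(\alpha),\qquad \cL\,R(\alpha,b)=8\,R(\alpha,b)-2\,\cS(A).
\]
\end{thmintro}

To pass from Theorem \ref{B} to Theorem \ref{A} one has to control degenerating metrics. We do not use gluing or collapsing theory for this. The pole of $Q$ along the orbifold locus is an intersection number on the family over a sphere linking that locus. The growth at infinity is bounded using the positivity of $Q$.

\medskip
\noindent\textbf{Related work:} Equations of the shape in Theorem \ref{B} were obtained as supersymmetry constraints in \cite[\S3]{LSWY} and \cite[\S3]{BCP}. The theta integrals were checked against them there, and \cite{BCP} traces the quadratic term to the pole of $1/\Phi_{10}$. We redo the part of that computation which we need, together with the estimates. For K3 surfaces with an involution, Yoshikawa \cite{Yoshikawa} expressed a different spectral quantity, the equivariant analytic torsion, by automorphic forms. Series expansions of the metrics near torus orbifolds are developed in \cite{KTZ} and \cite{FXY}.

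\section{Green potentials in families}

All integrals over $X$ are taken with respect to the volume form $\mu$, of total mass one. Laplacians on functions are $\operatorname{div}\operatorname{grad}$. The letters $c,C$ denote positive constants that do not depend on the period point.

\subsection{Preliminaries}

\subsubsection{Periods}
Let $\Lambda=H^2(X,\Z)$, with intersection form $x\cdot y$ of signature $(3,19)$, and let $\Gr$ be the space of positive $3$-planes in $\Lambda_\R$. A point $P$ gives a splitting $x=x_++x_-\in P\oplus P^\perp$ and a Euclidean product $\la x,y\ra=x_+\cdot y_+-x_-\cdot y_-$, with norm $|x|$. We give $T_P\Gr=P\otimes P^\perp$ the tensor product metric. For unit vectors $e\in P$ and $\beta\in P^\perp$, the geodesic tangent to $e\otimes\beta$ replaces $e$ by $e\cosh s+\beta\sinh s$.

A \emph{root} is a class $\delta\in\Lambda$ with $\delta\cdot\delta=-2$. Its \emph{wall} is the locus $\delta_+=0$. The walls are locally finite and have codimension three; let $\cT$ be their complement. We use the Torelli theorem in the following form \cite[\S12.K]{Besse}, \cite[\S3]{Baraglia}. There is a smooth family $\cX\to\cT$ of marked Ricci-flat K3 surfaces of volume one, whose fibre over $P$ has period point $P$, and every such metric occurs in it. The reflections in roots act on this family by fibrewise isometries, and so does $\Gamma=G\cap\mathrm O(\Lambda)$, where $G=\SO_0(\Lambda_\R)$. The fibres have no non-zero Killing fields.

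\subsubsection{Leaves}
We identify $G$ with a component of the space of orthonormal frames $(e_1,e_2,e_3,\alpha,b,\dots)$ of $\Lambda_\R$, where the $e_i$ span $P$. Then $Q(\alpha)$ and $R(\alpha,b)$ are functions on an open subset of full measure of $\Gamma\backslash G$. The group $\SO_0(3,1)$ acts on the right by moving the first four vectors within their span $W$. An orbit modulo $\SO(3)$ is a copy of $\HH_W$, which we call a \emph{leaf}. The operator $\cL$ is the sum of the second derivatives along the three geodesics tangent to the $e_i\otimes\alpha$.

Call a leaf \emph{generic} if the projections to $W$ of non-proportional roots are linearly independent. Almost all leaves are generic. On such a leaf the wall points are isolated, each lies on a single wall, and the leaf is transverse to that wall.

We need two classical facts about solutions of $\cL h=\kappa h$, $\kappa>0$.
\begin{enumerate}
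\item On a punctured ball with radial coordinate $r$, a solution that is $o(1/r)$ extends smoothly. A non-negative solution is the sum of a smooth solution and a non-negative multiple of a fundamental solution asymptotic to $1/r$ (B\^ocher's theorem).
\item A non-negative global solution with $\kappa=15$ is an integral of fifth powers of Poisson kernels against a positive measure \cite[\S2]{Sullivan}. In particular $|\nabla h|\le5h$.
\end{enumerate}

\begin{lem}\label{l:liouville}
Let $h\ge0$ be an integrable $\SO(3)$-invariant function on $\Gamma\backslash G$. Suppose that on almost every leaf $h$ is continuous and satisfies $\cL h\ge\kappa h$ weakly, for a constant $\kappa>0$. Then $h=0$ almost everywhere.
\end{lem}
\begin{proof}
By comparison with the radial solution, the mean of $h$ over a unit sphere in a leaf is at least $1+c$ times the value at the centre. Taking this mean is an average of right translations, so it preserves $\int_{\Gamma\backslash G}h$.
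\end{proof}

\subsubsection{Growth}
Let $d(P)$ be the distance in $\Gamma\backslash\Gr$ to a fixed base point. This quotient is covered by finitely many Siegel sets \cite{Borel}. On each of them the non-compact coordinates satisfy $t_1\ge t_2\ge t_3\ge0$ up to bounded errors, the volume density is $e^{-20t_1-18t_2-16t_3}$, and $d\le|t|+C$. Hence
\begin{equation}\label{e:volume}
e^{\kappa d}\in L^1(\Gamma\backslash\Gr)\qquad\text{for }\kappa<16.
\end{equation}
By Fubini's theorem, a $\Gamma$-invariant function $h\geq 0$ is integrable as soon as its integrals over the unit balls $B(P)\subset\Gr$ are $O(e^{\kappa d(P)})$ with $\kappa<16$.

Write $\sum'$ for a sum over the non-zero $x\in\Lambda$ with $x\cdot x\ge-2$. On compact subsets of $\cT$, the numbers $|x_+|$ for these $x$ are bounded away from zero. Near a wall point the same holds once the roots orthogonal to that point are left out. For a sufficiently small $c$, put
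\[
\nu(P)=\sum_{x\in\Lambda}e^{-c|x|^2},\qquad
\nu'(P)={\sum}'\frac{e^{-c|x|^2}}{|x_+|}.
\]
Moving $P$ a distance $d$ shrinks the norm in at most three orthogonal directions, by factors $e^{-t_i}$ with $|t|=d$. So $\nu\le Ce^{\sqrt3d}$, and non-zero lattice vectors have $|x|\ge ce^{-d}$. Moreover $\int_{B(P)}|x_+|^{-1}\le C/|x|$ for all real $x\neq0$, because $x_+\in\R^3$ depends submersively on the period point wherever $|x_+|/|x|$ is small. It follows that
\begin{equation}\label{e:nu}
\nu\le Ce^{2d},\qquad\int_{B(P)}\nu'\le Ce^{3d(P)}.
\end{equation}

\subsubsection{Identities on a hyperk\"ahler surface}
Let $\sigma_1,\sigma_2,\sigma_3$ be the parallel forms representing an orthonormal basis of $P$. Then $\sigma_i\wedge\sigma_j=\delta_{ij}\mu$, and the $\sqrt2\sigma_i$ are K\"ahler forms. For $2$-forms write $\{\omega,\omega'\}=\omega\wedge\omega'/\mu$, so that $f_{ab}=-\{a,b\}$. For a function $\psi$ put
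\[
d_i^c\psi=2\iota_{\nabla\psi}\sigma_i=-2d^*(\psi\sigma_i),\qquad D_i=dd_i^c .
\]
The operator $D_i$ depends only on the $i$-th complex structure, and $\{D_i\psi,\sigma_j\}=\delta_{ij}\Delta\psi$. By Stokes' theorem, $\psi\mapsto\{D_i\psi,\omega\}$ is symmetric when $\omega$ is a closed $(1,1)$-form for this structure. We denote by $\cG\ge0$ the Green operator of the Hodge Laplacian, by $\cH$ the harmonic projection, and by $(\,,\,)$ the $L^2$-product.

\begin{lem}\label{l:id}
Let $a,a'$ be anti-self-dual harmonic forms.
\begin{enumerate}
\item Put $[\psi,a\,|\,\chi,a']=\sum_i\int\{D_i\psi,a\}\,\cG\{D_i\chi,a'\}$. Then
\[
[\psi,a\,|\,\chi,a']+[\psi,a'\,|\,\chi,a]=2\int f_{aa'}\gd\psi\chi .
\]
\item $\sum_i\int\cG\{D_i\psi,a\}\cdot\cG\{D_i\chi,a'\}=\big(\psi a,(1-\cH)(\chi a')\big)$.
\item Put $\cK(\psi_1,\psi_2,\psi_3)=\sum_i\int\psi_1\{D_i\psi_2,D_i\psi_3\}$. Then
\[
\cK(\psi_1,\psi_2,\psi_3)=-2\sum_{\mathrm{cyclic}}\int\Delta\psi_1\,\gd{\psi_2}{\psi_3}.
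\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $E=d^*(\psi a)=-\iota_{\nabla\psi}a$ and $E'=d^*(\chi a')$. For any function $h$,
\[
\int h\{dE,\sigma_i\}=\big(dd^*(h\sigma_i),\psi a\big)=\tfrac12\int\psi\{D_ih,a\}=\tfrac12\int h\{D_i\psi,a\}.
\]
So the self-dual part of $dE$ is $\frac12\sum_i\{D_i\psi,a\}\sigma_i$. The operator $\cG$ acts componentwise on self-dual forms. The self-dual parts of two exact forms account for half of their $L^2$-product. Since $E,E'$ are coexact, we get
\[
\sum_i\int\{D_i\psi,a\}\,\cG^j\{D_i\chi,a'\}=2(dE,\cG^jdE')=2(E,\cG^{j-1}E'),\qquad j=1,2.
\]
For $j=1$, the pointwise identity $\iota_va\cdot\iota_wa'+\iota_va'\cdot\iota_wa=f_{aa'}\,v\cdot w$ gives (1). For $j=2$ we obtain $2(\psi a,dd^*\cG(\chi a'))$. On anti-self-dual forms, the anti-self-dual part of $2dd^*$ is the Hodge Laplacian, which gives (2).

For (3), diagonalize the Hessian of $\psi$ at a point, with eigenvalues $h_0,\dots,h_3$, and rotate the $\sigma_i$ into standard form. Then $\{D_1\psi,D_1\psi\}=4(h_0+h_1)(h_2+h_3)$, and similarly for $i=2,3$. By Bochner's formula,
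\[
\sum_i\{D_i\psi,D_i\psi\}=4\big((\Delta\psi)^2-|\nabla^2\psi|^2\big)=4\operatorname{div}(\Delta\psi\,\nabla\psi)-2\Delta|\nabla\psi|^2 .
\]
Now multiply by $\psi_1$, integrate and polarize.
\end{proof}

\subsection{The differential equations}

By Yau's theorem, the geodesic tangent to $e_i\otimes\beta$ is realized on a fixed complex surface. We keep the two forms $\sigma_j$, $j\ne i$, and move $\sigma=\sigma_i$ subject to $\sigma^2=\mu$. Then $\mu$ and $D=D_i$ are constant. Let a prime denote the derivative along this path, and let $a$ be a parallel section of $P^\perp$. We have
\begin{equation}\label{e:first}
\sigma'=\beta,\qquad\Delta'\psi=\{D\psi,\beta\},\qquad a'=\la a,\beta\ra\sigma+D\varphi_{a\beta}.
\end{equation}
Indeed, $\sigma'$ is a closed primitive $(1,1)$-form, hence harmonic, and $\Delta\psi=\{D\psi,\sigma\}$. By the $\partial\bar\partial$-lemma $a'=\la a,\beta\ra\sigma+D\psi$ for some $\psi$, and differentiating $a\wedge\sigma=0$ identifies $\psi$.

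Differentiating the definition of $\varphi_{aa}$ gives $\Delta\varphi_{aa}'=-\{D\varphi_{aa},\beta\}-2\{D\varphi_{a\beta},a\}$. Since $Q(a)=-\int\varphi_{aa}\Delta\varphi_{aa}$, we find
\begin{equation}\label{e:codazzi}
\nabla_{e_i\otimes\beta}\,Q(a)=\int\varphi_{aa}\{D_i\varphi_{aa},\beta\}+4\int\varphi_{aa}\{D_i\varphi_{a\beta},a\}=\partial_\beta T_i(a).
\end{equation}
Here $T_i(a)=\int\varphi_{aa}\{D_i\varphi_{aa},a\}$ is a quintic form on $P^\perp$, and $\partial_\beta$ is the derivative with respect to $a$ in the direction $\beta$.

\begin{thm}[= Theorem \ref{B}]\label{t:pde}
On $\HH_W\cap\cT$ one has $\cL Q(\alpha)=15Q(\alpha)$ and $\cL R(\alpha,b)=8R(\alpha,b)-2\cS(A)$.
\end{thm}
\begin{proof}
Put $p=\varphi_{\alpha\alpha}$, $m=\varphi_{\alpha b}$ and $n=\varphi_{bb}$, so that
\begin{equation}\label{e:f}
f_{\alpha\alpha}=1+\Delta p,\qquad f_{\alpha b}=\Delta m,\qquad f_{bb}=1+\Delta n .
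\end{equation}
Along the path in the direction $e_i\otimes\alpha$, write $U\psi=\{D\psi,\alpha\}$ and $V\psi=\{D\psi,b\}$. Then \eqref{e:first} reads $\Delta'=U$, $\alpha'=\sigma+Dp$, $b'=Dm$. Differentiating \eqref{e:f} once gives
\begin{equation}\label{e:one}
p'=3\,\cG Up,\qquad m'=\cG(2Um+Vp),\qquad n'=\cG(Un+2Vm),
\end{equation}
and differentiating twice gives
\begin{equation}\label{e:two}
\begin{aligned}
\Delta p''&=-4Up'-3\Delta p-3\{Dp,Dp\},\\
\Delta m''&=-3Um'-Vp'-2\Delta m-3\{Dp,Dm\},\\
\Delta n''&=-2Un'-2Vm'-\Delta n-\{Dn,Dp\}-2\{Dm,Dm\}.
\end{aligned}
\end{equation}
By \eqref{e:codazzi} we have $Q'=5\int pUp$, so $Q''=10\int p'Up-5Q+5\int p\{Dp,Dp\}$. Summing over $i$ with Lemma \ref{l:id},
\[
\cL Q=30\int(1+\Delta p)|\nabla p|^2-15Q-30\int\Delta p\,|\nabla p|^2=15Q .
\]

For the second equation, start from
\[
R''=2\int(p'n'-m'^2)+\int(np''+pn''-2mm'').
\]
Let $\hat p,\hat m,\hat n$ satisfy $\Delta\hat p=p$, $\Delta\hat m=m$, $\Delta\hat n=n$. Move these Laplacians onto the second derivatives and insert \eqref{e:two}. The terms $\Delta p,\Delta m,\Delta n$ of \eqref{e:two} contribute $-4R$ for each $i$. Thus
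\[
\cL R=-12R+\Sigma_1+\Sigma_2+\Sigma_3,
\]
where $\Sigma_1=2\sum_i\int(p'n'-m'^2)$, the sum $\Sigma_2$ collects the terms of \eqref{e:two} containing $U$ or $V$, and $\Sigma_3$ collects the brackets.

Put $\Psi_p=3p\alpha$, $\Psi_m=2m\alpha+pb$ and $\Psi_n=n\alpha+2mb$. Polarization gives
\[
A(a,b,c,k)=\int\big(\gd{\varphi_{ab}}{\varphi_{ck}}+\gd{\varphi_{ac}}{\varphi_{bk}}+\gd{\varphi_{bc}}{\varphi_{ak}}\big).
\]
So the $L^2$-products of $\Psi_p,\Psi_m,\Psi_n$ with $k\in P^\perp$ are $-A(\alpha,\alpha,\alpha,k)$, $-A(\alpha,\alpha,b,k)$ and $-A(\alpha,b,b,k)$. By \eqref{e:one} and Lemma \ref{l:id}(2),
\begin{align*}
\Sigma_1+2\cS(A)&=2(\Psi_p,\Psi_n)-2(\Psi_m,\Psi_m)
=\int\big((6pn-8m^2)f_{\alpha\alpha}+4pmf_{\alpha b}-2p^2f_{bb}\big)\\
&=\int(6pn-8m^2-2p^2)-\Xi .
\end{align*}
In the last step we used \eqref{e:f}, integrated by parts, and set
\[
\Xi=\int\big(6n|\nabla p|^2+2p\,\gd np+4p|\nabla m|^2-12m\,\gd pm\big).
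\]
Next, \eqref{e:one} and Lemma \ref{l:id}(1) give
\begin{align*}
\Sigma_2&=\sum_i\int\big(-4p'U\hat n-2n'U\hat p-2m'V\hat p+6m'U\hat m+2p'V\hat m\big)\\
&=-12[\hat n,\alpha|p,\alpha]-2[\hat p,\alpha|n,\alpha]+12[\hat m,\alpha|m,\alpha]-2[\hat p,b|p,b]\\
&\qquad-4\big([\hat p,\alpha|m,b]+[\hat p,b|m,\alpha]\big)+6\big([\hat m,\alpha|p,b]+[\hat m,b|p,\alpha]\big)\\
&=\int\big(f_{\alpha\alpha}h_1+f_{\alpha b}h_2+f_{bb}h_3\big),
\end{align*}
where
\begin{gather*}
h_1=-12\gd{\hat n}p-2\gd{\hat p}n+12\gd{\hat m}m,\\
h_2=-8\gd{\hat p}m+12\gd{\hat m}p,\qquad h_3=-2\gd{\hat p}p .
\end{gather*}
Finally, Lemma \ref{l:id}(3) gives
\begin{align*}
\Sigma_3&=-3\cK(\hat n,p,p)-\cK(\hat p,n,p)-2\cK(\hat p,m,m)+6\cK(\hat m,p,m)\\
&=\Xi-\int\big(h_1\Delta p+h_2\Delta m+h_3\Delta n\big).
\end{align*}
By \eqref{e:f}, $\Sigma_2+\Sigma_3=\Xi+\int(h_1+h_3)=\Xi+\int(14pn-12m^2+2p^2)$. Hence $\Sigma_1+\Sigma_2+\Sigma_3=20R-2\cS(A)$.
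\end{proof}

\subsection{Linking spheres and the pole of $Q$}

Let $P_0$ lie on the wall of $\delta$ and on no other wall. A \emph{linking sphere} is the boundary of a small $3$-ball transverse to the wall at $P_0$. Any two of them are homotopic in $\cT$, up to orientation.

\begin{lem}\label{l:link}
Let $S$ be a linking sphere, and let $w\in\Lambda_\R$ satisfy $w\cdot w=0$. Every class $\tilde w\in H^2(\cX|_S,\R)$ that restricts to $w$ on the fibres satisfies $\int\tilde w^3=\pm(w\cdot\delta)^3$.
\end{lem}
\begin{proof}
Since $H^1(X)=0$, extensions exist and are unique up to classes from $S$. As $w\cdot w=0$, the integral does not depend on the extension. We may therefore take for $S$ a small geodesic sphere about $P_0$ in the leaf of $P_0\oplus\R\delta$.

Give each fibre the complex structure whose K\"ahler class is a positive multiple of $\delta_+$. Then $\delta$ has type $(1,1)$ and positive degree, so it is effective by Riemann--Roch. Its area is smaller than that of an irreducible curve in any other class. Hence it is represented by a smooth rational curve. These curves are unique and infinitesimally rigid, so they form a smooth $S^2$-bundle $\cC\to S$ inside $\cX|_S$.

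The normal bundle of $\cC$ is $K_{\cC/S}\otimes K_{\cX/S}^{-1}$. The bundle $K_{\cX/S}$ is pulled back from the plane bundle $\delta_+^\perp\subset P$, which is isomorphic to $TS$ and so has degree $\pm2$. The bundle $K_{\cC/S}$ has fibre degree $-2$ and $c_1^2=0$. Therefore $\int[\cC]^3=\pm8$.

Write $w=w_0-\frac12(w\cdot\delta)\delta$ with $w_0\perp\delta$. There is a unique extension $\tilde w_0$ of $w_0$ that vanishes on $\cC$. The reflection in $\delta$ acts antipodally on $S$, so it reverses the orientation of $\cX|_S$. It preserves $\cC$ and $w_0$, hence also $\tilde w_0$. So $\int\tilde w_0^3=0$, and the cube of $\tilde w_0-\frac12(w\cdot\delta)[\cC]$ has the stated integral.
\end{proof}

\begin{prop}\label{p:pole}
Near the point where a generic leaf meets the wall of $\delta$,
\[
Q(\alpha)=\frac1{12\sqrt2\,\pi}\,\frac{\la\delta,\alpha\ra^4}{|\delta_+|}+O(1).
\]
\end{prop}
\begin{proof}
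We compute the number in Lemma \ref{l:link} with forms. Every tangent vector to $\cT$ has a unique lift to $\cX$ along which the Lie derivatives of the $\sigma_j$ are harmonic. Existence follows from \eqref{e:first} by linearity, and uniqueness from the absence of Killing fields. This defines a connection on $\cX$.

At a point of $\cT$ in the leaf, choose normal coordinates $s_i$ with $\partial_i=e_i\otimes\alpha$, and a radially parallel frame. Let $\nabla_i$ be the Lie derivative along the lift of $\partial_i$. Fix a null class $0\ne w\in W$, and write its harmonic form as $w=\sum w_j\sigma_j+t\alpha$. With $p=\varphi_{\alpha\alpha}$, equation \eqref{e:first} gives
\[
\partial_it=-w_i,\qquad\nabla_iw=d\lambda_i,\quad\text{where }\lambda_i=t\,d_i^cp .
\]
Let $Z$ be the bracket of the lifts of $\partial_1$ and $\partial_2$. The fibrewise $1$-form $\iota_Zw-\nabla_1\lambda_2+\nabla_2\lambda_1$ is closed, so it equals $d\gamma_{12}$ for a unique function $\gamma_{12}$ of mean zero. Define the other $\gamma_{ij}$ likewise. By Cartan's formula,
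\[
\tilde w=w+\sum_ids_i\wedge\lambda_i+\sum_{i<j}\gamma_{ij}\,ds_i\wedge ds_j
\]
is closed over any surface in the leaf. The fibre integral of $\tilde w^3$ is the $2$-form $\omega$ with
\begin{equation}\label{e:omega}
\omega_{12}=3\int\gamma_{12}\,w^2-6\int w\wedge\lambda_1\wedge\lambda_2 .
\end{equation}

At a point of the fibre take an orthonormal frame $\epsilon_0,\dots,\epsilon_3$ with $\nabla p=|\nabla p|\epsilon_0$ and $\sqrt2\sigma_i=\epsilon^{0i}+\epsilon^{jk}$ for cyclic $(i,j,k)$. Then $d_i^cp=\sqrt2|\nabla p|\epsilon^i$, and
\[
T_3:=T_3(\alpha)=-\int dp\wedge d_3^cp\wedge\alpha=\sqrt2\int|\nabla p|^2\alpha_{03}.
\]
Consequently $\int w\wedge\lambda_1\wedge\lambda_2=\sqrt2\,t^2(w_3Q+tT_3)$.

The formula $\nabla_iw=d\lambda_i$ holds for all constant classes in $W$. Applied to those that lie in $P$ at the given point, it shows that the Lie derivatives of $\sigma_1,\sigma_2,\sigma_3$ along $Z$ are $-D_2p$, $D_1p$ and $0$. The contractions of the vector field $2|\nabla p|\epsilon_3$ with these forms are $-d_2^cp$, $d_1^cp$ and $-\sqrt2\,dp$. Thus $Z=2|\nabla p|\epsilon_3$, and
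\[
d\gamma_{12}=-\sqrt2\,w_3\,dp+t\big(\iota_Z\alpha-\nabla_1(d_2^cp)+\nabla_2(d_1^cp)\big).
\]
Each of the three terms in the bracket has $L^2$-product $-\sqrt2\,T_3$ with $dp$. For the first this is immediate. For the second, write $\nabla_1(d_2^cp)=d_2^c(\nabla_1p)+\zeta$, where the first summand is coclosed. Differentiating the identity $d_2^c\psi\wedge\sigma_1=\sqrt2\,d\psi\wedge\sigma_3$ gives $\zeta\wedge\sigma_1=-d_2^cp\wedge\alpha$, so $\zeta(\epsilon_0)=2|\nabla p|\alpha_{03}$. The third is treated in the same way, using $d_1^c\psi\wedge\sigma_2=-\sqrt2\,d\psi\wedge\sigma_3$.

Since $w$ is null, $w^2=-t^2\Delta p\,\mu$. So $\int\gamma_{12}w^2=t^2(dp,d\gamma_{12})=-\sqrt2\,t^2(w_3Q+3tT_3)$. By \eqref{e:codazzi} we have $\partial_3Q=5T_3$, and \eqref{e:omega} becomes
\[
\omega=3\sqrt2\,*\big(Q\,d(t^3)-t^3\,dQ\big).
\]

By Theorem \ref{t:pde} and B\^ocher's theorem, $Q=c_0/r+O(1)$ with $c_0\ge0$, where $r$ is the distance to the wall point. The integral of $\omega$ over a shrinking sphere tends to $\pm12\sqrt2\,\pi c_0t^3$. At the wall point $|w\cdot\delta|=|t\la\delta,\alpha\ra|$, so Lemma \ref{l:link} gives $12\sqrt2\,\pi c_0=|\la\delta,\alpha\ra|^3$. It remains to note that $|\delta_+|=|\la\delta,\alpha\ra|\tanh r$.
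\end{proof}

\section{Comparison with the theta integrals}

\subsection{Overview}
We define theta integrals $F_1$ and $F_2$ of genus one and two, and show that they satisfy the equations of Theorem \ref{B} up to scaling. Identifying $A$ with a multiple of $F_1$ makes the two source terms agree. It also yields a lower bound for the first eigenvalue of $X$, which controls the growth of $R$. Lemma \ref{l:liouville} then gives Theorem \ref{A}.

\subsection{The kernels}\label{s:kernel}
Let $g\in\{1,2\}$, let $\Omega$ lie in the Siegel upper half-space $\mathfrak H_g$, and put $Y=\im\Omega$ and $d\mu_g=(\det Y)^{-g-1}\prod_{r\le s}d\re\Omega_{rs}\,dY_{rs}$. For $x=(x_1,\dots,x_g)\in\Lambda_\R^g$, let $M_\pm$ be the Gram matrix of the $x_{r,\pm}$ with respect to $\la\,,\,\ra$. For $a\in\Lambda_\R$ put $z_a=(\la x_r,a\ra)_r\in\R^g$. Given a polynomial $q$ in $x$, define
\[
\theta[q]=(\det Y)^{3/2}\sum_{x\in\Lambda^g}(\cN q)(x)\,e^{\pi i\tr(\Omega M_--\bar\Omega M_+)},\qquad
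\cN=\exp\Big(-\frac1{8\pi}\sum_{r,s}(Y^{-1})_{rs}\la\nabla_{x_r},\nabla_{x_s}\ra\Big).
\]
Suppose that $q$ depends only on the $z_k$ with $k\in P^\perp$. By Poisson summation (cf.\ \cite[Theorem 4.1]{Borcherds}, \cite{Roehrig}), an element of $\Sp_{2g}(\Z)$ with automorphy factor $J=C\Omega+D$ transforms $\theta[q(z)]$ into $(\det J)^8\,\theta[q(Jz)]$.

Write $u=z_\alpha$. We use
\[
q_1=u^4\quad(g=1),\qquad q_2=\det(u,z_b)^2\quad(g=2),\qquad B_{rs}=\theta[u_ru_sq_g].
\]
Then $\theta[q_g]$ and the $1$-form $\tr(B\,d\Omega)$ have weight $12$ if $g=1$ and weight $10$ if $g=2$.

Let $\xi_i=4\pi Yz_{e_i}$, and regard polynomials as functions of the $z_k$ and $\xi_i$, with $k$ in an orthonormal basis of $P^\perp$. Let $\bar\partial$ be the matrix with entries $\frac12(1+\delta_{rs})\partial/\partial\bar\Omega_{rs}$. Differentiating termwise and using $\cN^{-1}z_a\,\cN=z_a+\frac1{4\pi}Y^{-1}\partial_{z_a}$ for unit vectors $a$, one finds
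\begin{align}
\nabla_{e_i\otimes k}\,\theta[q]&=\theta\big[(z_k\cdot\xi_i-\partial_{z_k}\cdot\partial_{\xi_i})q\big],\label{e:boost}\\
\big(Y(\bar\partial\,\theta[q])Y\big)_{rs}&=\frac i{16\pi}\,\theta\Big[\Big(\sum_k\partial_{z_{k,r}}\partial_{z_{k,s}}-\sum_i\xi_{i,r}\xi_{i,s}\Big)q\Big].\label{e:dbar}
\end{align}

\begin{lem}\label{l:kernel}
Put $\kappa_1=15$, $\kappa_2=8$ and $Z=(\det Y)^{-g-1}YBY$. Then
\[
(\cL-\kappa_g)\,\theta[q_g]=16\pi i\,(\det Y)^{g+1}\sum_{r\le s}\frac{\partial Z_{rs}}{\partial\bar\Omega_{rs}} .
\]
\end{lem}
\begin{proof}
Let $j$ be the degree of $q_g$ in $u$. By \eqref{e:boost},
\[
\cL\theta[q_g]=\theta\Big[\sum_i(u\cdot\xi_i)^2q_g-3(j+g)q_g\Big].
\]
Since $(u\cdot\partial_{z_b})q_2=0$, Euler's identity gives
\[
\sum_{k,r,s}\partial_{z_{k,r}}\partial_{z_{k,s}}(u_ru_sq_g)=(j+g)(j+g+1)q_g .
\]
Now apply \eqref{e:dbar} to $u_ru_sq_g$ and sum over $r,s$. As $(j+g)(j+g-2)=\kappa_g$, we get
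\[
(\cL-\kappa_g)\theta[q_g]=16\pi i\sum_{r,s,l,l'}Y_{rl}Y_{sl'}\,\bar\partial_{ll'}B_{rs}.
\]
This is the stated expression, because $\sum_{l,l'}\bar\partial_{ll'}\big((\det Y)^{-g-1}Y_{rl}Y_{sl'}\big)=0$.
\end{proof}

\subsection{Genus one}
Let $\cF_1$ be the standard fundamental domain of $\SL_2(\Z)$, with coordinate $\tau$ and $y=\im\tau$. For $P\in\cT$ and $a_1,\dots,a_4\in P^\perp$, put
\[
F_1(a_1,\dots,a_4)=\lim_{N\to\infty}\int_{\cF_1\cap\{y\le N\}}\frac{\theta[z_{a_1}\cdots z_{a_4}]}{\eta^{24}}\,d\mu_1,
\]
and abbreviate $F_1(a)=F_1(a,a,a,a)$.

\begin{prop}\label{p:one}
One has $A=F_1/8\pi$, and $\int_{B(P)}|A|\le Ce^{3d(P)}$.
\end{prop}
\begin{proof}
Write $\eta^{-24}=\sum_{l\ge-1}c(l)e^{2\pi il\tau}$, so that $c(-1)=1$ and $|c(l)|\le Ce^{2\pi l}$. The mean of $\theta[q]/\eta^{24}$ over $\re\tau$ is
\[
y^{3/2}\sum_{x\cdot x\ge-2}c\big(\tfrac12x\cdot x\big)\,(\cN q)(x)\,e^{-2\pi y|x_+|^2}.
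\]
For $y\ge2$ the summand is $O(e^{-c|x|^2}e^{-\pi y|x_+|^2})$. If $q$ is homogeneous of degree $2j$, then $(\cN q)(0)=O(y^{-j})$. Hence the limit exists and is smooth on $\cT$, and $|F_1|\le C(\nu+\nu')$. By \eqref{e:nu}, $F_1$ satisfies the stated bound and is integrable.

Near a point on a single wall only the terms $x=\pm\delta$ are unbounded. They give
\[
F_1(\alpha)=2\la\delta,\alpha\ra^4\int_2^\infty y^{-1/2}e^{-2\pi y|\delta_+|^2}dy+O(1)=\frac{\sqrt2\,\la\delta,\alpha\ra^4}{|\delta_+|}+O(1).
\]
Lemma \ref{l:kernel} and Stokes' theorem give $\cL F_1(\alpha)=15F_1(\alpha)$ on $\cT$. Indeed, the boundary term is a multiple of the mean of $\theta[u^6]/\eta^{24}$ at height $N$, which is $O(N^{-3/2})$.

Put $h=Q-F_1/24\pi$. By Theorem \ref{t:pde} and Proposition \ref{p:pole}, $h(\alpha)$ extends to a smooth solution of $\cL h=15h$ on each generic leaf. Its negative part is a subsolution. Since $Q\ge0$, that part is at most $|F_1|/24\pi$, so it vanishes by Lemma \ref{l:liouville}. Thus $h\ge0$, and the leafwise gradient of $h$ has length at most $5h$. By continuity, both statements hold at all points of $\cT$ and for all $\alpha$.

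By \eqref{e:codazzi} and \eqref{e:boost}, there are quintic forms $\tilde T_i$ with $\nabla_{e_i\otimes\beta}h=\partial_\beta\tilde T_i$. Taking $\beta=\alpha$, the gradient bound becomes $\sum_i\tilde T_i(\alpha)^2\le h(\alpha)^2$. Let $\bar h(P)$ be the integral of $h$ over the unit sphere $S^{18}\subset P^\perp$. By the divergence theorem, the derivative of $\bar h$ along a unit vector $\sum e_i\otimes\beta_i$ is
\[
\sum_i\int_{S^{18}}\partial_{\beta_i}\tilde T_i=23\int_{S^{18}}\sum_i\tilde T_i(\alpha)\la\alpha,\beta_i\ra\le23\,\bar h .
\]
The walls have codimension three, so $\bar h\le Ce^{23d}$. By \eqref{e:volume}, $\sqrt h$ is integrable. On a generic leaf, either $h\equiv0$, or $h>0$ and
\[
\cL\sqrt h=\Big(\frac{15}2-\frac{|\nabla h|^2}{4h^2}\Big)\sqrt h\ge\frac54\sqrt h .
\]
Lemma \ref{l:liouville} gives $h=0$, that is, $3Q=F_1/8\pi$.
\end{proof}

\subsection{The first eigenvalue}
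Let $\lambda(P)$ be the first positive eigenvalue of $-\Delta$, and let $H_s$ be the heat kernel. On a closed manifold of non-negative Ricci curvature one has $H_s(x,x)\le C/\operatorname{vol}B(x,\sqrt s)$ \cite{LiYau}, $\lambda\operatorname{diam}^2\le C$ \cite{Cheng}, and $\|\nabla e^{s\Delta}\psi\|_\infty\le(2s)^{-1/2}\|\psi\|_\infty$ \cite[\S4.7]{BGL}. With the Bishop--Gromov inequality, these give
\begin{equation}\label{e:heat}
H_s(x,x)\le C\big(1+(\lambda s)^{-1}\big)^2,\qquad\|\nabla\psi\|_\infty\le C\sqrt\lambda
\end{equation}
for every first eigenfunction $\psi$ with $\int\psi^2=1$. For the second bound take $s=1/\lambda$.

\begin{lem}\label{l:lambda}
One has $\lambda^{-1}\le Ce^{4d}$ on $\cT$.
\end{lem}
\begin{proof}
The function $\lambda$ is locally Lipschitz. Where it is differentiable, its derivative along a unit vector $e_i\otimes\beta$ is $-\int\psi\{D_i\psi,\beta\}=\int d\psi\wedge d_i^c\psi\wedge\beta$, by \eqref{e:first}. This is bounded by
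\[
\int f_{\beta\beta}^{1/2}|\nabla\psi|^2\le\Big(\lambda\int f_{\beta\beta}|\nabla\psi|^2\Big)^{1/2}.
\]
By \eqref{e:heat}, $\int f_{\beta\beta}|\nabla\psi|^2\le C\lambda$. Bochner's formula gives $\|\nabla^2\psi\|_2=\lambda$, so we also have
\[
\int f_{\beta\beta}|\nabla\psi|^2=\lambda-\int\gd{\varphi_{\beta\beta}}{|\nabla\psi|^2}\le\lambda\big(1+C\sqrt{\lambda Q(\beta)}\big).
\]
A unit tangent vector $\sum e_i\otimes\beta_i$ has $\sum|\beta_i|\le\sqrt3$. Therefore
\[
|\nabla\log\lambda|\le C,\qquad|\nabla\log\lambda|\le\sqrt3+C\sqrt{\lambda|A|}.
\]
Let $\ell(P)$ be the mean of $-\log\lambda$ over a ball of fixed radius about $P$. Choose the radius so small that unit infinitesimal transvections at $P$ have length at most $2$ on the ball. The first inequality gives $|\ell+\log\lambda|\le C$. The second, together with Proposition \ref{p:one}, gives $|\nabla\ell|\le2\sqrt3+Ce^{(3d-\ell)/2}$. So $|\nabla\ell|\le4$ wherever $\ell-3d$ exceeds a fixed constant. Integrating along a shortest geodesic from the base point gives $\ell\le4d+C$.
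\end{proof}

\begin{cor}\label{c:R}
The function $R(\alpha,b)$ is integrable on $\Gamma\backslash G$. At the wall points of a generic leaf it is $o(1/r)$.
\end{cor}
\begin{proof}
By polarization it suffices to bound $\int\varphi_{aa}^2$ for unit vectors $a$. This is at most $Q(a)/\lambda$, whose integral over $B(P)$ is $O(e^{7d})$. Integrability follows from \eqref{e:volume}.

Now split the eigenfunction expansion of $\varphi_{aa}$ at an eigenvalue $N$. Since $\|f_{aa}\|_1=1$, the estimate \eqref{e:heat} gives
\[
\int\varphi_{aa}^2\le\frac{Q(a)}N+\frac{e^2}{\lambda^2}\,\|e^{\Delta/N}f_{aa}\|_2^2\le\frac{Q(a)}N+\frac C{\lambda^2}\Big(1+\frac N\lambda\Big)^2 .
\]
Near the wall point $\lambda$ is bounded below and $Q(a)\le C(\nu+\nu')=O(1/r)$. As $N$ is arbitrary, the claim follows.
\end{proof}

\subsection{Genus two}\label{s:two}
Write $\Omega=\left(\begin{smallmatrix}\tau_1&v\\v&\tau_2\end{smallmatrix}\right)$, $y_r=\im\tau_r$ and $y_{12}=\im v$. Let $\cF_2$ be Siegel's fundamental domain. Its part with $y_2\ge2$ is given by
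\begin{equation}\label{e:F2}
\tau_1\in\cF_1,\qquad0\le2y_{12}\le y_1\le y_2,\qquad|\re v|,\ |\re\tau_2|\le\tfrac12 .
\end{equation}
We use the following properties of $\Phi_{10}$; see \cite[\S9]{Klingen} and \cite[Appendix A]{BCP}. In $\cF_2$ it vanishes only along $v=0$. It is normalized by
\[
\Phi_{10}=(2\pi iv)^2\,\eta(\tau_1)^{24}\eta(\tau_2)^{24}\,(1+O(v^2)).
\]
Its reciprocal is a Laurent series in $e^{2\pi i\tau_1}$ and $e^{2\pi i\tau_2}$ with all exponents at least $-1$. For $y_{12}>0$ the leading term is
\begin{equation}\label{e:polar}
e^{-2\pi i(\tau_1+\tau_2)}\sum_{l\ge1}l\,e^{2\pi ilv}.
\end{equation}

Integrals across the pole are principal values, obtained by removing a shrinking tube. Locally this replaces $v^{-2}$ by the distribution $-\partial_v(1/v)$, which has order one. The function $\rho=\det Y/y_1$ on $\cF_2$ satisfies $\frac34y_2\le\rho\le y_2$. Where it is large, it descends to a locally Lipschitz function on $\Sp_4(\Z)\backslash\mathfrak H_2$. Fix a smooth function $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

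\begin{definition}
The regularized integral in Theorem \ref{A} is
\[
F_2(a,b)=\lim_{N\to\infty}\ \pv\int_{\cF_2}\chi(\rho/N)\,\frac{\theta[\det(z_a,z_b)^2]}{\Phi_{10}}\,d\mu_2 .
\]
\end{definition}

\begin{lem}\label{l:cusp}
Let $j\in\{0,1\}$, and let $\psi(Y)$ be bounded together with $\partial\psi/\partial y_{12}$. For $y\ge20$, let $J(y)$ be the principal value integral of $\psi\,\rho^j\,\theta[u_2^{2j}q_2]/(\Phi_{10}\det Y^3)$ over the slice $\cF_2\cap\{y_2=y\}$. Then
\[
|J(y)|\le C\nu\,\Big(y^{-2}+y^{j-1}{\sum}'e^{-c|x|^2}e^{-cy|x_+|^2}\Big).
\]
\end{lem}
\begin{proof}
The entries of $Y^{-1}$ are bounded, and those with an index $2$ are $O(1/y)$. So $\rho^j\cN(u_2^{2j}q_2)(x)$ is $O(y^j(1+|x|)^6)$. For $x_2=0$ it is $O(y^{-1}(1+|x|)^6)$, since the polynomial has degree $2j+2$ in $x_2$. The same bounds hold for its $y_{12}$-derivative.

Apart from this polynomial and $\psi\,(\det Y)^{-3/2}$, the term of $x=(x_1,x_2)$ is
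\[
E_x(\Omega)\,e^{-2\pi\tr(YM_+)},\qquad E_x=e^{\pi i\tr(\Omega(M_--M_+))}/\Phi_{10}.
\]
The function $E_x$ is meromorphic and periodic. Its mean over $\re\tau_2$ vanishes unless $x_2\cdot x_2\ge-2$. We divide the slice into three regions. In each we first average over some of the real parts, and then move the corresponding imaginary parts to fixed values:
\begin{enumerate}
\item[(a)] If $y_1\le10$, average over $\re\tau_2$ and move $y_2$ to $10$.
\item[(b)] If $y_1\ge10$ and $y_{12}\le1$, average over $\re\tau_1,\re\tau_2$ and move $y_1,y_2$ to $2$.
\item[(c)] If $y_1\ge10$ and $y_{12}\ge1$, average over $\re\Omega$ and move $Y$ to $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$.
\end{enumerate}
Call the resulting matrix $Y_0$. The segment from $Y$ to $Y_0$ stays in \eqref{e:F2}. So for $v\ne0$ it meets no pole, and the average of $E_x$ is unchanged by Cauchy's theorem. The matrix $Y_0$ ranges over a compact set of positive matrices, and $Y-Y_0\ge\operatorname{diag}(0,y/5)$. The averaged term is therefore the product of
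\[
e^{-2\pi\tr((Y-Y_0)M_+)}\le e^{-cy|x_{2,+}|^2}
\]
and its value at $Y_0$.

In (c) this value is $O(e^{-c|x|^2})$. In (a) and (b) it is $v^{-2}$ times a function whose $C^1$-norm in $v$ is $O(e^{-c|x|^2})$, and the displayed factor does not depend on $v$. The principal value over $v$ is bounded by the $C^1$-norm, because $v^{-2}$ integrates to zero over half-annuli. Finally $\int(\det Y)^{-3/2}dy_1\,dy_{12}$ is $O(y^{-3/2})$ over (a) and (b), and $O(y^{-1})$ over (c). Summing over $x_1$ gives the factor $\nu$.
\end{proof}

\begin{prop}\label{p:two}
The limit defining $F_2$ exists locally uniformly on $\cT$ and does not depend on $\chi$. The function $F_2(\alpha,b)$ is integrable on $\Gamma\backslash G$, and it is $O(|\log r|)$ at the wall points of a generic leaf. Away from the walls it satisfies, in the weak sense,
\[
(\cL-8)F_2(\alpha,b)=-4\pi\,\cS(F_1).
\]
\end{prop}
\begin{proof}
The integral with $N=20$ is $O(\nu^2)$. Apply Lemma \ref{l:cusp} with $j=0$ to differences of cut-off functions, and integrate over $y$. This gives convergence, independence of $\chi$, and
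\[
|F_2(\alpha,b)|\le C\nu\Big(\nu+{\sum}'e^{-c|x|^2}\log\big(2+|x_+|^{-1}\big)\Big)\le C\nu(\nu+\nu').
\]
The bound at the walls follows, and so does integrability, by \eqref{e:volume} and \eqref{e:nu}.

Now apply $\cL-8$ to the integral with fixed $N$. By Lemma \ref{l:kernel}, the integrand becomes $\chi(\rho/N)$ times the divergence of an invariant vector field, a multiple of the dual of $\tr(B\,d\Omega)/\Phi_{10}$. Integration by parts on the quotient leaves one term from the cut-off and one from the pole.

We have $Y(\bar\partial\log\rho)Y=\frac i2\operatorname{diag}(0,\rho)$. So the first term is a multiple of
\[
\pv\int_{\cF_2}\frac\rho N\,\chi'\Big(\frac\rho N\Big)\,\frac{\rho\,\theta[u_2^2q_2]}{\Phi_{10}}\,d\mu_2 .
\]
By Lemma \ref{l:cusp} with $j=1$, it tends to zero locally uniformly on $\cT$.

For the second term we use that $\pv\int v^{-2}\,\partial_{\bar v}h\;d\re v\,d\im v=-\pi\,\partial_vh(0)$ for test functions $h$. The cut-off, $\det Y$ and $v^2/\Phi_{10}$ are even in $v$, so only $\partial_v(YBY)_{12}$ contributes. At $v=0$, and for $q$ depending only on the $z_k$, termwise differentiation gives
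\[
\partial_v\theta[q]=\sum_k\theta\Big[\Big(2\pi i\,z_{k,1}z_{k,2}+\frac i{2y_2}z_{k,1}\partial_{z_{k,2}}+\frac i{2y_1}z_{k,2}\partial_{z_{k,1}}\Big)q\Big].
\]
After summation over $k$, the two vector fields annihilate $q_2$. For $q=u_1u_2q_2$ they therefore contribute $\frac i2(y_1B_{11}+y_2B_{22})$ to $y_1y_2\,\partial_vB_{12}$. This cancels the derivatives of the two factors $Y$, since $\partial_vy_{12}=-\frac i2$. Hence
\[
\partial_v(YBY)_{12}\big|_{v=0}=2\pi i\,y_1y_2\sum_k\theta[z_{k,1}z_{k,2}\,u_1u_2\,q_2].
\]
A fundamental domain for a tube around the polar divisor is a half-disc bundle over the half $y_1\le y_2$ of $\cF_1\times\cF_1$. This gives a factor $\frac14$, and the total constant is $\frac14\cdot16\pi i\cdot(2\pi i)^{-2}\cdot(-\pi)\cdot2\pi i=-2\pi$. So the second term is
\[
-2\pi\sum_k\int_{\cF_1\times\cF_1}\chi\Big(\frac{\max(y_1,y_2)}N\Big)\,\frac{\theta[z_{k,1}z_{k,2}\,u_1u_2\,(u_1z_{b,2}-u_2z_{b,1})^2]}{\eta(\tau_1)^{24}\,\eta(\tau_2)^{24}}\,d\mu_1\,d\mu_1 .
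\]
At $v=0$ the theta series of a monomial is a product of two series of genus one. Expanding the square and letting $N\to\infty$ gives $-4\pi\cS(F_1)$.
\end{proof}

\subsection{The formula and a Massey product}

\begin{thm}[= Theorem \ref{A}]
For all $P\in\cT$ and $a,b\in P^\perp$ one has $R(a,b)=F_2(a,b)/128\pi^3$.
\end{thm}
\begin{proof}
A linear substitution in $(a,b)$ multiplies both sides by the square of its determinant. So we may restrict to orthonormal pairs $(\alpha,b)$. Put $h=R-F_2/128\pi^3$. By Theorem \ref{t:pde} and Propositions \ref{p:one} and \ref{p:two}, away from the walls
\[
(\cL-8)h=\Big(-\frac2{64\pi^2}+\frac{4\pi}{128\pi^3}\Big)\cS(F_1)=0 .
\]
By Corollary \ref{c:R} and Proposition \ref{p:two}, $h$ is integrable, and its singularities on generic leaves are removable. Lemma \ref{l:liouville} applied to $|h|$ shows that $h=0$ almost everywhere. Since $h$ is continuous over $\cT$, it vanishes identically.
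\end{proof}

On functions, the hyperk\"ahler operator $dd_Id_Jd_K$ is $\psi\mapsto(\Delta^2\psi)\mu$, up to sign. Let $a,b,c,e\in P^\perp$ be pairwise orthogonal. Then $a\wedge b=(\Delta^2\psi_{ab})\mu$ and $b\wedge c=(\Delta^2\psi_{bc})\mu$ for functions that are unique up to constants. In analogy with the Massey products for $\partial\bar\partial$ of \cite{AT}, we form the number
\[
\la a,b,c\ra\cdot e=\int_X(\psi_{ab}\,c-\psi_{bc}\,a)\wedge e=\int_X(\varphi_{ab}\varphi_{ce}-\varphi_{bc}\varphi_{ae}).
\]
It does not depend on the constants. The last expression, taken for arbitrary classes in $P^\perp$, is an algebraic curvature tensor with sectional form $R$. So it is determined by Theorem \ref{A}. The products for $\partial\bar\partial$ vanish on compact hyperk\"ahler manifolds, which are strongly formal \cite{Contro}. The present ones need not vanish.

\begin{cor}\label{c:massey}
There are Ricci-flat metrics on $X$ and pairwise orthogonal $a,b,c,e\in P^\perp$ with $\la a,b,c\ra\cdot e\ne0$.
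\end{cor}
\begin{proof}
Choose $P_0$ such that the roots orthogonal to it form a system $A_2$, spanning a plane $E$. Let $P_s$ be a generic geodesic from $P_0$, so that $|\delta_+|\asymp s$ for these six roots. For parallel sections $a,b$ of $P_s^\perp$, let $[a,b]$ be the determinant of their projections to $E$ at $s=0$. We claim that
\begin{equation}\label{e:A2}
R(a,b)=\frac3{16\pi^2}\,[a,b]^2\log\frac1s+O(1)\qquad(s\to0).
\end{equation}
In the proof of Lemma \ref{l:cusp}, unbounded contributions to $F_2$ can only come from region (c), with $x_2$ a root in $E$. There the average vanishes unless $x_1\cdot x_1\ge-2$, and $Y-Y_0\ge\operatorname{diag}(y_1,y_2)/5$. So the terms in which $x_1$ is neither zero nor a root in $E$ decay exponentially in $y_1$, and their sum is bounded. The corrections made by $\cN$ carry a factor $O(1/y_1)$, and their contribution is bounded too. The determinant vanishes for $x_1\in\{0,\pm x_2\}$.

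By \eqref{e:polar}, what remains are the twelve pairs of roots with $x_1\cdot x_2=1$. Each has Fourier coefficient $1$ and $\det(z_a,z_b)^2=3[a,b]^2+O(s)$, and each is weighted by
\[
\int_{\text{(c)}}(\det Y)^{-3/2}e^{-2\pi\tr(YM_+)}\,dY=\frac{2\pi}3\log\frac1s+O(1).
\]
To see this equality, note that $\tr(YM_+)\asymp s^2y_2$. The measure $(\det Y)^{-3/2}dY$ is $d\log\det Y$ times the hyperbolic area on reduced matrices of determinant one, which has total mass $\pi/6$. Thus $F_2=24\pi[a,b]^2\log(1/s)+O(1)$, and \eqref{e:A2} follows from Theorem \ref{A}.

By polarization, $\la a,b,c\ra\cdot e=\frac3{16\pi^2}[a,c][b,e]\log(1/s)+O(1)$. Take orthonormal vectors $k_1,\dots,k_4\in P_0^\perp$ with $k_1,k_2\in E$. For $a,b=k_1\pm k_3$ and $c,e=k_2\pm k_4$, the product is unbounded as $s\to0$.
\end{proof}

\begin{rem}
The constant in Theorem \ref{A} can be checked against the following heuristic, which is not used above. As $s\to0$, the metric develops a singularity $\R^4/\Z_3$, resolved at scale $\sqrt s$. For an orthonormal basis $a,b$ of $E$, the densities $f_{aa}$ and $f_{bb}$ concentrate there with mass one, and $f_{ab}$ with mass zero. At distance $r\gg\sqrt s$ from the singular point one then expects $\varphi_{aa}\approx\varphi_{bb}\approx-3/(4\pi^2r^2)$ and $\varphi_{ab}\approx0$. This gives
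\[
R(a,b)\approx\int_{\sqrt s}^1\Big(\frac3{4\pi^2r^2}\Big)^2\,\frac{2\pi^2}3\,r^3\,dr=\frac3{16\pi^2}\log\frac1s,
\]
in agreement with \eqref{e:A2}.
\end{rem}

\end{document}
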